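# Continuity of the percolation probability for every integrable connection function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the random connection model in $\mathbb R^d$ and long-range percolation on $\mathbb Z^d$, for $d\ge2$. We prove that the percolation probability is a continuous function of the connection function in the $L^1$ norm. No decay rate, regularity, or rotational or lattice symmetry is assumed. Consequently, for every integrable connection function not supported on a line, there is no infinite cluster at criticality, percolation survives truncation to a finite range, and the critical value depends continuously on the connection function.

## 1. Introduction

Let $d\ge2$, and let $G$ be $\mathbb R^d$ with Lebesgue measure or $\mathbb Z^d$ with counting measure. A *kernel* is a measurable function $f:G\to[0,1]$ with $f(-x)=f(x)$ and $\int f<\infty$. On $\mathbb Z^d$ we also require $f(0)=0$ and $f<1$.

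Let $V$ be a Poisson process of intensity one if $G=\mathbb R^d$, and let $V=\mathbb Z^d$ otherwise. The random graph $\Gamma$ joins each pair $x,y\in V$ independently with probability $f(x-y)$. Let $\theta(f)$ be the probability that a vertex at the origin lies in an infinite cluster.

Franceschetti, Penrose and Rosoman [FPR] studied how the phase transition depends on $f$. They proved strict monotonicity of the critical intensity for radial nonincreasing kernels of finite range, and set aside infinite range. We settle the companion question of continuous dependence, for all kernels.

**Theorem 1.** *Let $d\ge2$ and let $f$ be a kernel. If $G=\mathbb Z^d$, assume that the support of $f$ is not contained in a line. If $f_j$ are kernels with $\|f_j-f\|_1\to0$, then $\theta(f_j)\to\theta(f)$.*

The assumption on the support cannot be dropped, since the one-dimensional $1/x^2$ model has a discontinuous transition [AN].

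The usual one-parameter families are the following.

* **Continuum.** $J$ is a kernel on $\mathbb R^d$ with $\int J>0$, and $t$ is the Poisson intensity.
* **Lattice.** $J:\mathbb Z^d\setminus\{0\}\to[0,\infty)$ is even, summable and not supported on a line. The edge probabilities are $1-e^{-tJ}$.

In both cases write $\theta(t,J)$ for the percolation probability. The critical value $t_c(J)=\inf\{t:\theta(t,J)>0\}$ lies in $(0,\infty)$; see [Pen] for the continuum.

**Corollary 2.** *In both settings, for every $d\ge2$ and every such $J$:*

1. *(Criticality.) $\theta(t_c(J),J)=0$, and $\theta$ is jointly continuous in $t>0$ and $J\in L^1$.*
2. *(Truncation.) If $\theta(t,J)>0$, then $\theta(t',J\mathbf 1_{|x|\le N})>0$ for some $N<\infty$ and $t'<t$.*
3. *(Locality.) If $\|J_j-J\|_1\to0$, then $t_c(J_j)\to t_c(J)$.*

### Previous results

*Criticality on the lattice.* Kozma and Nitzan [KN] reduced $\theta(p_c)=0$ for nearest-neighbour percolation to an inequality on finite graphs. That inequality was proved in 2026 [Le, BL, O1]; see also [Go], and [O2] for quasi-transitive graphs.

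For long-range models, Berger [Be] treated $J(x)\ge c|x|^{-s}$ with $s<2d$, and Hutchcroft [Hu] made this quantitative. Angel, de la Riva, Panagiotis and Shi [ARPS] treated exponential decay in $d=2$. Pei [Pe] treated kernels that have all the lattice symmetries, are positive on nearest neighbours, and satisfy $\liminf_n n^d\sum_{\|x\|>n}J(x)=0$. These results leave open even the power law $|x|^{-2d}$. Corollary 2 covers it, and so completes the proof of the prediction recorded in [Hu] that the transition is continuous for all power laws when $d\ge2$.

*Criticality in the continuum.* This was known for the planar Boolean model (see [ATT]), in mean-field regimes [HHLM], and for heavy tails [Mö]. To my knowledge, Corollary 2(1) is new even for Gilbert's graph in $\mathbb R^3$.

*Truncation and locality.* For summable kernels these were known under decay or regularity assumptions: exponential decay (Meester and Steif [MS]), power laws with $s<2d$ (Berger [Be]; Moreno Alonso and Komjáthy [MK], who also prove joint continuity of $\theta$ in that range), and symmetric kernels with $J(x)=O(|x|^{-2d})$ (Bäumler [Bä]). Hartarsky, Severo and Teixeira [HST] solved the truncation problem for non-summable kernels. Corollary 2(2) solves the general summable case.

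### Method

We use the renormalisation strategy of [GM, KN, O1], with the Kozma–Nitzan inequality as an input. There are three obstacles.

The main one is that a cluster can leave a box by an edge much longer than the box. Section 3 shows that there are always scales at which such edges are not needed. Otherwise the long edges would make more mergers than there are large clusters to merge. This count is in the spirit of the uniqueness proof of [AKN], and it replaces all tail assumptions.

The second obstacle is the lack of symmetry. As in Martineau and Tassion [MT], we work with adapted parallelograms. Section 4 finds them using the result of Section 3.

The third is that long edges jump over any separating surface. Section 5 therefore glues connections through a sparse random family of balls. As in [Pe], we measure entrances by their total weight.

## 2. Preliminaries

Write $\Lambda_r$ for the closed Euclidean ball of radius $r$ about $0$. For a set $S$, let $|S|$ be the measure of $S\cap G$ and $\#S$ the cardinality of $S$. A *cell* is a cube $z+[0,1)^d$ with $z\in\mathbb Z^d$, and $\langle S\rangle$ is the number of cells meeting $S$.

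The subgraph induced on $V\cap D$ is $\Gamma[D]$. We write "$S\leftrightarrow T$ in $D$" if $\Gamma[D]$ contains a path from a vertex in $S$ to a vertex in $T$.

The graphs $\Gamma^x$ and $\Gamma^{x,y}$ have vertices added at $x$, or at $x$ and $y$, with independent edges. On the lattice they equal $\Gamma$. An event that treats a deterministic point $x$ as a vertex is evaluated in $\Gamma^x$.

We use the following standard facts. See [HHLM, MPS] for the continuum versions of (F1), (F2) and (F5).

**(F1) Mecke formula.** $\mathbb E\sum_{x\in V}h(x,\Gamma)=\int\mathbb E\,h(x,\Gamma^x)\,dx$, and likewise for pairs of distinct vertices.

**(F2) Harris–FKG inequality.** Increasing events are positively correlated, and so are decreasing events. This gives the *square-root trick*: if a union of boundedly many increasing events has probability tending to one, so does the most likely of them.

**(F3) Uniqueness** [AKN, CL1]. Suppose that $\theta(f)>0$ and, on the lattice, that the support of $f$ generates $\mathbb Z^d$. Then $\Gamma$, and hence $\Gamma^0$, almost surely has exactly one infinite cluster.

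**(F4) Coupling.** The graphs for two kernels $f,f'$ can be built on the same vertices, possibly including one added vertex. This can be done so that all edges with an endpoint in a bounded set $D$ agree, except with probability at most $(|D|+1)\|f-f'\|_1$.

**(F5) Exploration.** Explore a cluster by successively revealing the neighbours of discovered vertices. Unexamined edges keep their law. In the continuum, the undiscovered vertices form a Poisson process of intensity at most one.

Put $\kappa(f)=\min\{e^{-1},\mathbb P(0\text{ is isolated})\}$. This is positive and continuous in $f\in L^1$.

Condition on the graph outside a region $T$, and let $K$ be a set of vertices outside $T$ determined by that graph. Let $N$ count the cells containing a vertex of $T$ adjacent to $K$. Then $N$ is a sum of independent Bernoulli variables with parameters at most $1-\kappa$. If $\mu$ is its conditional mean, then conditionally
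$$\mathbb P(N=0)\ge e^{-\mu/\kappa},\qquad \operatorname{Var}N\le\mu.\tag{1}$$

If $\Lambda$ is a ball containing $y$, let $N^y_\Lambda$ be the number of vertices of $\Gamma^y[\Lambda]$. For any event $S$, the Cauchy–Schwarz inequality gives
$$\mathbb E\big[\mathbf 1_S/N^y_\Lambda\big]\ge \mathbb P(S)^2/(|\Lambda|+1).\tag{2}$$

The recent result that we use is the hyperedge form of the Kozma–Nitzan inequality.

**Theorem A** ([O1, Proposition 2.1]; see also [BL]). *Let the hyperedges of a finite hypergraph be open independently, with arbitrary probabilities. An open hyperedge joins all its nodes. For nodes $o,b$ and a nonempty set of nodes $A$,*
$$\mathbb P(o\leftrightarrow A,\ o\leftrightarrow b)\ge\mathbb P(o\leftrightarrow A)\min_{a\in A}\mathbb P(a\leftrightarrow b).$$

**Lemma 3.** *Let $D$ be bounded. Add to $\Gamma[D]$ a finite set $F$ of extra sites, each present independently with a prescribed probability. Independently join pairs in $F$ with prescribed probabilities, and join $a\in F$ to $x\in V\cap D$ with probability $g_a(x)$, where $g_a$ is measurable.*

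*Suppose that $o,b\in F$ and all sites of $A\subset F$ are always present. If $\mathbb P(a\not\leftrightarrow b)\le\varepsilon$ for every $a\in A$, then $\mathbb P(o\leftrightarrow A,\ o\not\leftrightarrow b)\le\varepsilon$.*

*Proof.* First consider independent site-bond percolation on a finite graph. Take as nodes the sites $v$ and the pairs $(v,e)$, where $v$ is an endpoint of the bond $e$. Represent site $v$ by the hyperedge $\{v\}\cup\{(v,e):e\ni v\}$. Represent the bond $e=uv$ by $\{(u,e),(v,e)\}$. Connections between present sites are preserved, so Theorem A gives
$$\mathbb P(o\leftrightarrow A,\ o\not\leftrightarrow b)\le\max_{a\in A}\mathbb P(a\not\leftrightarrow b).$$
This covers the lattice.

In the continuum, approximate $f(x-y)$ and the $g_a$ in $L^1$ by step functions based on a finite partition of $D$. Then approximate the Poisson number of vertices in each part by a binomial number. The result is a finite site-bond model. At each step, the law of the connections among $F$ converges in total variation. The inequality therefore passes to the limit. ∎

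## 3. Escape without overshoot

In Sections 3 and 4, fix $f$ as in (F3), and write $\theta=\theta(f)>0$ and $\kappa=\kappa(f)$. Most objects depend on an integer $n$. "With high probability" (whp) means with probability tending to one as $n\to\infty$.

By (F3), we can choose $r_n\ge n$ so that whp the following event $U_n$ holds in $\Gamma^0$:

* every finite cluster meeting $\Lambda_n$ is contained in $\Lambda_{r_n}$;
* all vertices of the infinite cluster in $\Lambda_n$ are connected in $\Lambda_{r_n}$.

This has the following consequence.

**(T)** If $D\supset\Lambda_{r_n}$, then on $U_n\cap\{0\leftrightarrow\infty\}$ every vertex outside $\Lambda_{r_n}$ that is connected to $\Lambda_n$ in $D$ is connected to $0$ in $D$.

Choose $R_n\ge nr_n$ so large that
$$|\Lambda_{r_n}|\int_{|z|>R_n}f(z)\,dz\to0.\tag{3}$$

**Proposition 4.** *Let $\varphi=\varphi_n$ and $\psi=\psi_n$ be seminorms on $\mathbb R^d$, both at most $1$ on $\Lambda_{R_n}$. Suppose that whp*
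$$\Lambda_n\leftrightarrow\{\varphi>1\}\ \text{ in }\{\psi\le1\}.\tag{4}$$
*Then there are $w=w_n\ge1$ such that whp*
$$\Lambda_n\leftrightarrow\{\varphi>w\}\ \text{ in }\{\varphi\le3w,\ \psi\le5\}.\tag{5}$$

*Proof.* Let $F(w)$ be the event that (5) fails. If the conclusion is false, there is $c>0$ such that, along a subsequence,
$$\mathbb P(F(w))\ge c\qquad\text{for all }w\ge1.$$
We work along this subsequence. Put
$$Z=\{z\in G:\varphi(z)>2,\ \psi(z)\le2\},\qquad \tau=\int_Zf,\qquad D_0=\{\varphi\le1,\ \psi\le1\}.$$
The *$\varphi$-length* of an edge $xy$ is $\varphi(y-x)$.

**Step 1: clusters in $D_0$ are much larger than $1/\tau$.** Let $K$ be the set of vertices connected to $\Lambda_n$ in $D_0$. Both $K$ and $F(1)$ are determined by $\Gamma[\{\varphi\le3\}]$.

On $F(1)$, the connection (4) requires an edge from $K$ to $\{\varphi>3,\psi\le1\}$. Such an edge has displacement in $Z$. So the conditional mean number of these edges is at most $\tau\#K$, with the convention $0\cdot\infty=0$. By (1) and (F2), for each fixed $t$,
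$$\mathbb P\big((4)\text{ fails}\big)\ge e^{-t/\kappa}\,\mathbb P\big(F(1),\ \tau\#K\le t\big)\ge c\,e^{-t/\kappa}\,\mathbb P(\tau\#K\le t).$$
Thus $\tau>0$ for large $n$, and $\tau\#K\to\infty$ in probability. By (3), $\tau\#(V\cap\Lambda_{r_n})\to0$ in probability.

Fix $t>4\cdot9^d/(c\theta^2)$. By (T), the probability that $0\leftrightarrow\infty$ while the cluster of $0$ in $D_0$ has fewer than $t/\tau$ vertices tends to zero. The same holds with $D_0$ replaced by $D_1=D_0\cap\Lambda_M$, if $M=M_n$ is large enough. Take $M$ so large that also $\int_{Z\cap\Lambda_M}f\ge\tau/2$.

Call a vertex $x$ *big* if its cluster in $x+D_1$ has at least $t/\tau$ vertices. Then
$$\mathbb P(0\leftrightarrow\infty,\ 0\text{ is not big})\to0.\tag{6}$$

**Step 2: a long edge often has no detour.** For $z\in Z$, consider $\Gamma^{0,z}$ with the edge $0z$ deleted. A *detour* is a path from $0$ to $z$ in $\{\psi\le5\}$ whose edges all have $\varphi$-length at most $\varphi(z)$. We claim that, uniformly in $z\in Z$,
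$$\mathbb P(0\text{ and }z\text{ are big, and there is no detour})\ge c\theta^2-o(1).\tag{7}$$

Choose $m=m_n\le n/2$ tending to infinity so slowly that $(|\Lambda_m|+1)\int_{|x|>n/2}f\to0$. Choose events $E_m$, determined by $\Gamma^0[\Lambda_m]$, with $\mathbb P(E_m\triangle\{0\leftrightarrow\infty\})\to0$.

Put $w=\varphi(z)/2>1$. Since $\varphi\le1$ on $\Lambda_n$,
$$z+\Lambda_n\subset\{\varphi>w\}.\tag{8}$$
Let $F'$ be the event that $F(w)$ holds after all vertices in the two disjoint balls $\Lambda_m$ and $z+\Lambda_m$ are deleted. Then $\mathbb P(F')\ge c$. The events $F'$, $E_m$ and the translate of $E_m$ by $z$ are independent. By (6) and the choice of $m$, the following therefore hold together with probability at least $c\theta^2-o(1)$:

* $F'$ occurs;
* $0$ and $z$ are big;
* every edge with an endpoint in one of the two balls has Euclidean length at most $n/2$.

Suppose that there is also a detour. Let $v$ be its first vertex with $\varphi(v)>w$. Then $\varphi(v)\le3w$. Let $u$ be its last vertex in $\Lambda_n$ before $v$.

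The vertices strictly between $u$ and $v$ lie in $\{\varphi\le w\}\setminus\Lambda_n$, so they avoid both balls. The successor of $u$ is outside $\Lambda_n$, so $u\notin\Lambda_m$. By (8), the predecessor of $v$ is outside $z+\Lambda_n$, so $v\notin z+\Lambda_m$. The segment from $u$ to $v$ thus avoids both balls, contradicting $F'$. This proves (7).

**Step 3: counting mergers.** Let $W=\{\psi\le1\}\cap\Lambda_M$, a symmetric convex body. By the usual packing argument, $4W\cap G$ is covered by at most $9^d$ translates of $W$ centred in $G$. Hence $|4W|\le9^d|W|$.

Call an ordered pair $(x,y)$ of adjacent big vertices a *bridge* if:

* $x\in W$ and $y-x\in Z\cap\Lambda_M$;
* every other path from $x$ to $y$ in $4W$ has an edge of $\varphi$-length greater than $\varphi(y-x)$.

For $x\in W$ we have $4W\subset x+\{\psi\le5\}$. So (F1) and (7) give
$$\mathbb E\#\{\text{bridges}\}\ge|W|\,\frac\tau2\,\big(c\theta^2-o(1)\big).\tag{9}$$

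Now consider the components of $\Gamma[4W]$ formed by the edges of $\varphi$-length at most $2$. Each endpoint $v$ of a bridge lies in $3W$. Hence $v+D_1\subset4W$. All edges within $v+D_1$ have $\varphi$-length at most $2$, so the component of $v$ has at least $t/\tau$ vertices. There are at most $\tau\#(V\cap4W)/t$ components of that size.

The edges underlying the bridges form a forest on these components. Indeed, on any cycle, including a loop or a double edge, a bridge of greatest $\varphi$-length would violate the definition. Each edge gives at most two ordered pairs. Therefore
$$\mathbb E\#\{\text{bridges}\}\le2\cdot9^d\,|W|\,\tau/t.$$
By the choice of $t$, this contradicts (9) for large $n$. ∎

## 4. Two independent directions

Let $O_s$ be the closed $\ell^1$ ball of radius $s$ in $\mathbb R^2$. Let $\mathcal E=\{(\pm1,0),(0,\pm1)\}$, and put $\rho=6400$.

**Proposition 5.** *Along a subsequence there are linear maps $\Pi_n:\mathbb R^d\to\mathbb R^2$, with $\|\Pi_n\|\to0$, having the following property. Put*
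$$D_n=\Pi_n^{-1}(O_\rho),\qquad T_{n,e}=\Pi_n^{-1}(e+O_{1/10}),$$
*and let $C_n$ be the cluster of $0$ in $\Gamma^0[D_n]$. Then for every $e\in\mathcal E$ and every $k$,*
$$\mathbb P\big(0\leftrightarrow\infty,\ \langle C_n\cap T_{n,e}\rangle<k\big)\to0.\tag{10}$$

*Proof.* For a linear map $\Pi:\mathbb R^d\to\mathbb R^2$, let $Y(\Pi)$ be the following increasing event: there are vertices $u,v$, each connected to $\Lambda_n$ in $\Pi^{-1}([-20,20]^2)$, with
$$|\det(\Pi u,\Pi v)|\ge1/4.$$
We first find maps of norm $O(1/R_n)$ for which this event holds whp. We pass to subsequences freely.

**Step 1: one direction.** Let $e_1,\dots,e_d$ be the coordinate vectors. Whp the infinite cluster meets $\Lambda_n$ and each ball $30R_ne_i+\Lambda_n$. By uniqueness, we can choose $L_n\ge R_n$ so that whp
$$\Lambda_n\leftrightarrow30R_ne_i+\Lambda_n\ \text{ in }\Lambda_{L_n},\qquad i=1,\dots,d.\tag{11}$$

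Apply Proposition 4 with $\varphi(x)=\|x\|_\infty/L_n$ and $\psi=0$. We obtain $\ell\ge L_n$ such that whp $\Lambda_n\leftrightarrow\{\|x\|_\infty>\ell\}$ in $Q=[-3\ell,3\ell]^d$.

For $s\in[-3,3]$ and $w>0$, define
$$H(s,w)=\big\{\Lambda_n\leftrightarrow\{|x_1|>\ell\}\text{ in }Q\cap\{|x_2-sx_1|\le w\}\big\}.$$
By the square-root trick, after relabelling coordinates, $H(0,3\ell)$ holds whp. Choose positive $\varepsilon_n\to0$ with $\mathbb P(H(0,3\ell)^c)\le\varepsilon_n^{501}$.

Let $w$ be the smallest of $R_n,2R_n,4R_n,\dots$ for which some $s\in[-3,3]$ satisfies $\mathbb P(H(s,w)^c)\le\varepsilon_n$. Fix such an $s$.

**Step 2: a second direction.** Consider the event
$$X=\big\{\Lambda_n\leftrightarrow\{|x_2-sx_1|>20w\}\text{ in }Q\big\}.$$

*Case (a): $X$ holds whp along a subsequence.* Apply Proposition 4 with
$$\varphi(x)=\frac{|x_2-sx_1|}{20w},\qquad\psi(x)=\frac{\|x\|_\infty}{3\ell}.$$
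We obtain $w'\ge20w$ such that whp $\Lambda_n$ is connected in $5Q\cap\{|x_2-sx_1|\le3w'\}$ to a vertex $v$ with $|v_2-sv_1|>w'$.

Let $u$ be the endpoint of a path realising $H(s,w)$, and put $\Pi x=(x_1/\ell,\ (x_2-sx_1)/w')$. Then $|\det(\Pi u,\Pi v)|\ge1-15/20=1/4$. So $Y(\Pi)$ holds whp.

*Case (b): $\mathbb P(X^c)\ge c>0$ for all large $n$.* If $w=R_n$, then (11) implies $X$. Hence $w\ge2R_n$ for large $n$. By minimality of $w$,
$$\mathbb P(H(s',w/2)^c)>\varepsilon_n\qquad\text{for every }s'\in[-3,3].$$
Put $\Pi x=(x_1/\ell,\ (x_2-sx_1)/w)$. Let $I=\{\sigma\in[-3,3]:|\sigma-s|\le20w/\ell\}$. Choose a set $\mathcal N\subset I$ of at most $500$ points such that every point of $I$ is within $w/(12\ell)$ of $\mathcal N$.

Suppose that $H(0,3\ell)$ occurs but neither $X$ nor $Y(\Pi)$ does. Take a path realising $H(0,3\ell)$, with endpoint $u$. Since $X$ fails, the path lies in $\Pi^{-1}([-20,20]^2)$, and $\sigma=u_2/u_1$ belongs to $I$. Since $Y(\Pi)$ fails, every vertex $v$ of the path satisfies
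$$\frac14>|\det(\Pi u,\Pi v)|=\frac{|u_1|}{\ell}\cdot\frac{|v_2-\sigma v_1|}{w}\ge\frac{|v_2-\sigma v_1|}{w}.$$
Choose $s'\in\mathcal N$ within $w/(12\ell)$ of $\sigma$. As $|v_1|\le3\ell$, the path realises $H(s',w/2)$.

Thus $H(0,3\ell)$ fails whenever $X$, $Y(\Pi)$ and all $H(s',w/2)$ with $s'\in\mathcal N$ fail. By (F2),
$$c\;\mathbb P(Y(\Pi)^c)\;\varepsilon_n^{500}\le\varepsilon_n^{501}.$$
So $Y(\Pi)$ holds whp in this case too.

**Step 3: normalisation.** Partition $[-20,20]^2$ into a fixed finite number of squares of $\ell^1$ diameter at most $10^{-4}$. By the square-root trick, there are two squares, containing points $p,q$ with $|\det(p,q)|\ge1/4$, whose preimages under $\Pi$ are whp both connected to $\Lambda_n$ in $\Pi^{-1}([-20,20]^2)$.

The inverse of the matrix with columns $p,q$ has $\ell^1$ operator norm at most $160$. Let $\Pi_n$ be $\Pi$ followed by this inverse. Then $r_n\|\Pi_n\|\to0$, and whp
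$$\Lambda_n\leftrightarrow T_{n,e}\ \text{ in }D_n\tag{12}$$
for $e=(1,0)$ and $e=(0,1)$. The symmetry $x\mapsto-x$ gives the other two directions.

**Step 4: many cells.** For large $n$ we have $\Lambda_{r_n}\subset D_n\setminus T_{n,e}$. Let $K$ be the set of vertices connected to $\Lambda_n$ in $D_n\setminus T_{n,e}$. Let $N$ count the cells containing a vertex of $T_{n,e}$ adjacent to $K$.

By (12), $\mathbb P(N=0)\to0$. The first bound in (1) shows that the conditional mean of $N$ tends to infinity in probability. The second then shows that $N$ does too. Now (T) gives (10). ∎

## 5. Gluing

A *source* on a region $D$ is an extra vertex $o$, joined independently to each $x\in V\cap D$ with probability $g(x)$. Here $g:D\to[0,1]$ is any measurable function. Its *cluster* $C$ is the set of vertices of $\Gamma[D]$ connected to $o$.

A *target* is specified by a set $T\subset D$ and a number $h\in[0,1]$. Mark each cell independently with probability $h$. Join an extra vertex $b$ to all vertices of $T$ in marked cells. For $y\in V\cap D$, the event $y\leftrightarrow b$ refers to paths not using $o$.

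Given $r\ge\sqrt d$ and a set $B$, let $\mathcal B_r(B)$ be the family of balls $z+\Lambda_r$, $z\in\mathbb Z^d$, for which the cell $z+[0,1)^d$ meets $B$. Each ball contains its cell.

A vertex $y$ in a ball $\Lambda\subset D$ is a *$\delta$-seed* of $\Lambda$ if
$$\mathbb P\big(y\not\leftrightarrow b\mid\Gamma[\Lambda]\big)\le\delta.$$

The next lemma does not assume that the kernel percolates.

**Lemma 6.** *For every $\varepsilon\in(0,1)$ there is $\delta\in(0,1)$ such that, for all $r\ge\sqrt d$ and $\eta,\kappa_0\in(0,1)$, there is $k$ with the following property.*

*Take any kernel $f$ with $\kappa(f)\ge\kappa_0$, bounded sets $B,D$, and a target in $D$. Suppose that every $\Lambda\in\mathcal B_r(B)$ lies in $D$, and that every $y\in\Lambda\cap G$ is a $\delta$-seed of $\Lambda$ in $\Gamma^y$ with probability at least $\eta$. Then every source on $D$ satisfies*
$$\mathbb P\big(\langle C\cap B\rangle\ge k,\ o\not\leftrightarrow b\big)\le6\varepsilon.$$

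*Proof.* Put $t=\log(1/\varepsilon)$ and $\delta=\varepsilon^2/(t+1)$. The balls can be divided into $a=(\lfloor2r\rfloor+1)^d$ classes of pairwise disjoint balls. In particular, each point lies in at most $a$ balls. Choose an integer $M$ with
$$\frac{\eta^2}{|\Lambda_r|+1}\cdot\frac{\varepsilon M}{a}\ge t.\tag{13}$$

**Step 1: many entrances.** Give the balls of $\mathcal B_r(B)$ independent heights, with $\mathbb P(\text{height}\ge j)=2^{-j}$ for integers $j\ge0$. Define:

* $\Sigma_j$, the union of the balls of height at least $j$;
* $K_j$, the cluster of $o$ in $D\setminus\Sigma_j$;
* $Y_j$, the set of vertices in $\Sigma_j$ adjacent to $K_j\cup\{o\}$.

Then $Y_j\ne\emptyset$ exactly when $C$ meets $\Sigma_j$.

Reveal which balls have height at least $j$, and explore $K_j$ and $Y_j$. Suppose that $1\le\#Y_j\le M$. By (F5), with conditional probability at least $\kappa_0^M$, no vertex of $Y_j$ has a neighbour in $\Gamma[D]$ outside $K_j\cup Y_j$. Independently, with probability at least $2^{-aM}$, no ball meeting $Y_j$ has height greater than $j$.

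If both happen, $C$ meets $\Sigma_j$ but not $\Sigma_{j+1}$. These last events are disjoint for different $j$. Hence
$$\sum_{j\ge0}\mathbb P(1\le\#Y_j\le M)\le(2^a/\kappa_0)^M.$$
So some $j\le j_0:=\lceil(2^a/\kappa_0)^M/\varepsilon\rceil$ satisfies $\mathbb P(1\le\#Y_j\le M)\le\varepsilon$.

Choose $k$ with $(1-2^{-j_0})^k\le\varepsilon$. Since the heights are independent of $C$,
$$\mathbb P\big(\langle C\cap B\rangle\ge k,\ \#Y_j\le M\big)\le2\varepsilon.\tag{14}$$

**Step 2: a good entrance.** Fix this $j$, drop it from the notation, and condition on the family of balls forming $\Sigma$. Let $\xi=\Gamma[\Sigma]$, and define the following functions of $\xi$:
$$u(y)=\mathbb P(y\not\leftrightarrow b\mid\xi),\qquad A=\{y\in V\cap\Sigma:u(y)\le\varepsilon\}.$$

The set $K$ is independent of $\xi$. Given $K$ and $\xi$, each vertex $y\in\Sigma$ belongs to $Y$ independently with probability
$$\gamma(y)=1-(1-g(y))\prod_{x\in K}(1-f(x-y)).$$
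Let $\mu=\int_\Sigma\gamma=\mathbb E[\#Y\mid K]$. By Markov's inequality,
$$\mathbb P(\#Y>M,\ \mu\le\varepsilon M)\le\varepsilon.\tag{15}$$

Now condition on $K$, and suppose that $\mu>\varepsilon M$. Among the balls forming $\Sigma$ there are disjoint ones $\Lambda^1,\Lambda^2,\dots$ with $\sum_i\int_{\Lambda^i}\gamma\ge\varepsilon M/a$.

Let $E_i$ be the event that $Y$ contains a $\delta$-seed of $\Lambda^i$. These events are conditionally independent. The indicator of $E_i$ is at least the fraction of vertices of $\Lambda^i$ that are seeds belonging to $Y$. So (F1) and (2) give
$$\mathbb P(E_i\mid K)\ge\frac{\eta^2}{|\Lambda_r|+1}\int_{\Lambda^i}\gamma.$$
By (13), we can discard some of the balls so that $t\le\sum_i\mathbb P(E_i\mid K)\le t+1$. The conditional probability that no remaining $E_i$ occurs is at most $e^{-t}=\varepsilon$.

On $E_i$, let $y_i$ be the lexicographically first seed of $\Lambda^i$ in $Y$. Given $K$, $\Gamma[\Lambda^i]$ and $Y\cap\Lambda^i$, the graph $\xi$ has the same law as it has given $\Gamma[\Lambda^i]$ alone. The definition of a seed therefore gives
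$$\mathbb E[u(y_i)\mathbf 1_{E_i}\mid K]\le\delta\,\mathbb P(E_i\mid K).$$
The conditional probability that some $E_i$ occurs with $y_i\notin A$ is thus at most $(t+1)\delta/\varepsilon=\varepsilon$. Hence
$$\mathbb P(\mu>\varepsilon M,\ Y\cap A=\emptyset)\le2\varepsilon.\tag{16}$$

**Step 3: the connection inequality.** Condition on $\Sigma$ and $\xi$, but not on $K$. Then $A$ is deterministic. Apply Lemma 3 to the region $D\setminus\Sigma$. The extra sites are $o$, $b$, the vertices of $\xi$, and one site for each cell meeting $T$. A cell site is present with probability $h$, and is joined to $b$ and to all vertices of $T$ in that cell. We obtain
$$\mathbb P(Y\cap A\ne\emptyset,\ o\not\leftrightarrow b)\le\varepsilon.$$
Adding (14), (15) and (16) proves the lemma. ∎

The next lemma will supply seeds, including at the boundary of a ball.

**Lemma 7.** *Let $f$ be as in (F3), and let $\delta>0$. There are $r\ge\sqrt d$ and $\eta_0>0$ such that, for every $y\in\Lambda_r\cap G$, the event*
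$$S_y=\big\{\mathbb P(y\not\leftrightarrow\infty\mid\Gamma^y[\Lambda_r])\le\delta\big\}$$
*has probability at least $\eta_0$.*

*Proof.* Since $f$ is even and not concentrated on a hyperplane, compactness of the sphere gives $a\ge1$ such that, for every unit vector $e$,
$$\int_{|z|\le a,\ z\cdot e\ge1/a}f(z)\,dz\ge1/a.$$
If $|y|\ge a^3$ and $e=-y/|y|$, every $z$ in this domain satisfies
$$|y+z|^2\le|y|^2-2|y|/a+a^2\le|y|^2-1.\tag{17}$$

Put $\pi(y)=\mathbb P(S_y)$. As $s\to\infty$, the martingale $\mathbb P(0\not\leftrightarrow\infty\mid\Gamma^0[\Lambda_s])$ converges in $L^2$ to the indicator of $\{0\not\leftrightarrow\infty\}$. Conditioning on a larger region only reduces the $L^2$ error. We can therefore fix $r$ so large that $\pi(y)\ge\theta(f)/2$ whenever $|y|\le a^3$.

The event $S_y$ holds if $y$ is adjacent to a vertex $x\in V\cap\Lambda_r$ with $\mathbb P(x\not\leftrightarrow\infty\mid\Gamma[\Lambda_r])\le\delta$. Its indicator is at least the fraction of vertices of $V\cap\Lambda_r$ with these two properties. Using (F1) and (2) in the continuum, and (F2) on the lattice, we get
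$$\pi(y)\ge\frac1{|\Lambda_r|+1}\int_{\Lambda_r}f(x-y)\,\pi(x)^2\,dx.$$
By (17), induction on $\lceil|y|^2\rceil$ now gives a uniform positive lower bound on $\Lambda_r$. ∎

## 6. Proof of Theorem 1

We have
$$1-\theta(f)=\sup_r\mathbb P(\text{the cluster of }0\text{ is contained in }\Lambda_r).$$
Each probability on the right is continuous in $f$ by (F4). So $\theta$ is upper semicontinuous.

It remains to prove lower semicontinuity at a kernel $f$ with $\theta=\theta(f)>0$. On the lattice, restrict all kernels to the subgroup generated by the support of $f$. This subgroup is isomorphic to $\mathbb Z^{d'}$ with $d'\ge2$. The restriction preserves $\theta(f)$ and can only decrease $\theta(f_j)$. We may thus assume that (F3) applies.

Put $L=13000$, so that $\rho+4<L/2$. Given one of the maps $\Pi=\Pi_n$ of Proposition 5, define
$$B(p)=\Pi^{-1}(p+O_3)\quad(p\in\mathbb R^2),\qquad Q_v=\Pi^{-1}\big(Lv+[-L/2,L/2)^2\big)\quad(v\in\mathbb Z^2).$$
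The *blocks* $Q_v$ partition space. Write $\mathbb P'$ for the law of the graph with kernel $f'$.

**Proposition 8.** *For every $\alpha\in(0,1)$ there are $k$ and $n$ such that the following hold for all kernels $f'$ sufficiently close to $f$ in $L^1$.*

*(i) The set $K_0$ of vertices of $V$ connected to $0$ in $Q_0$ satisfies $\mathbb P'(\langle K_0\cap B(0)\rangle\ge k)\ge\theta-\alpha$.*

*(ii) For all neighbours $u,v\in\mathbb Z^2$ and every source on $Q_u\cup Q_v$, its cluster $C$ satisfies*
$$\mathbb P'\big(\langle C\cap B(Lu)\rangle\ge k,\ \langle C\cap B(Lv)\rangle<k\big)\le\alpha.$$

*Proof.* Choose constants in the following order.

1. Put $\varepsilon=\alpha/(28L)$, and take $\delta$ from Lemma 6.
2. Take $r$, $\eta_0$ and the events $S_y$ from Lemma 7, applied with $\delta/4$.
3. Take $k$ from Lemma 6, with $\eta=\eta_0/2$ and $\kappa_0=\kappa(f)/2$.
4. Put $h=\varepsilon/k$ and $\beta=\min\{\delta\eta_0/16,\ \alpha/2\}$. Choose $k'\ge k$ with $(1-h)^{k'}\le\beta$.

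By Proposition 5, we can then choose $n$ with $\Pi(\Lambda_{2r})\subset O_{1/4}$, and a bounded set $D^*\subset D_n$, such that
$$\mathbb P(0\leftrightarrow\infty,\ M_e^c)\le\beta\qquad(e\in\mathcal E).\tag{18}$$
Here $M_e$ is the event that the cluster of $0$ in $D^*$ meets $T_{n,e}$ in at least $2^dk'$ cells. The factor $2^d$ ensures that at least $k'$ cells are met after any translation.

Finally, take $f'$ so close to $f$ that $\kappa(f')\ge\kappa_0$ and the coupling error in (F4) for $D^*\cup\Lambda_{2r}$ is at most $\beta$.

Since $D^*\subset Q_0$ and $T_{n,e}\subset B(0)$, part (i) follows from (18).

For (ii), let $p,p'$ lie on the segment $[Lu,Lv]$, with $\|p-p'\|_1\le1/4$. Use the target specified by $T=B(p')$ and $h$. We check the seed hypothesis of Lemma 6 under $\mathbb P'$.

Let $y\in\Lambda\in\mathcal B_r(B(p))$. Then $\|\Pi y-p'\|_1\le7/2$. Moving the coordinate of largest absolute value by one unit towards zero gives $e\in\mathcal E$ with $\|\Pi y+e-p'\|_1\le5/2$. Consequently
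$$y+T_{n,e}\subset B(p'),\qquad \Lambda\cup(y+D^*)\subset Q_u\cup Q_v.$$

Let $S$ be the event of Lemma 7 for $y$, translated to the ball $\Lambda$. We regard it as a fixed set of graphs on $\Lambda$, defined using $f$. Let $M$ be the translate of $M_e$ by $y$. By (18),
$$\mathbb P(S\cap M^c)\le\tfrac\delta4\,\mathbb P(S)+\beta.$$
Passing to $\mathbb P'$ costs at most $\beta$. On $M$, the chance that none of the cells reached in $T$ is marked is at most $\beta$. Hence
$$\mathbb P'(S,\ y\not\leftrightarrow b)\le\tfrac\delta4\,\mathbb P(S)+3\beta.$$
Since $S$ is determined by $\Gamma^y[\Lambda]$, Markov's inequality gives
$$\mathbb P'(y\text{ is a }\delta\text{-seed of }\Lambda)\ge\mathbb P(S)-\beta-\tfrac14\mathbb P(S)-3\beta/\delta\ge\eta_0/2.$$

This estimate uses only paths within a fixed distance of $y$. We can therefore apply Lemma 6 to $B(p)\cap\Lambda_N$, with the domain and target intersected with $\Lambda_{N'}$, for large $N'$. Also, if a cluster meets $T$ in fewer than $k$ cells, it is joined to $b$ with conditional probability at most $kh=\varepsilon$. Letting $N'\to\infty$ and then $N\to\infty$, we obtain
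$$\mathbb P'\big(\langle C\cap B(p)\rangle\ge k,\ \langle C\cap B(p')\rangle<k\big)\le7\varepsilon.$$
Summing over $4L$ steps from $Lu$ to $Lv$ proves (ii). ∎

**The exploration.** Fix a small $\alpha$, and take $k,n,f'$ as in Proposition 8.

A set $K$ of vertices outside $Q_v$ defines a source on $Q_v$, with
$$g_K(y)=1-\prod_{x\in K}(1-f'(x-y)).$$
Let $q(K,v)$ be the probability that the cluster of this source in $Q_v$ meets $B(Lv)$ in fewer than $k$ cells. Call a set $K\subset Q_u$ *good* if $\langle K\cap B(Lu)\rangle\ge k$ and $q(K,v)\le\sqrt\alpha$ for all four neighbours $v$ of $u$.

Let $K$ be the cluster in $Q_u$ of any source on $Q_u$. Extend that source by zero to a neighbouring block $Q_v$. Its cluster in $Q_u\cup Q_v$ contains $K$, and also the cluster that $K$ generates in $Q_v$. So part (ii) gives
$$\mathbb E'\big[\mathbf 1\{\langle K\cap B(Lu)\rangle\ge k\}\,q(K,v)\big]\le\alpha.$$
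By Markov's inequality,
$$\mathbb P'\big(\langle K\cap B(Lu)\rangle\ge k,\ K\text{ is not good}\big)\le4\sqrt\alpha.\tag{19}$$

Start by revealing $\Gamma^0[Q_0]$. The set $K_0$ is the cluster of a source: take $g=f'$ in the continuum and $g=\mathbf 1_{\{0\}}$ on the lattice. By (i) and (19), $K_0$ is good with probability at least $\theta-5\sqrt\alpha$.

As long as it is possible, choose by a fixed rule an unexamined $v\in\mathbb Z^2$ adjacent to an examined $u$ for which $K_u$ is good. Reveal $\Gamma[Q_v]$ and the edges between $K_u$ and $Q_v$. Let $K_v$ be the set of vertices connected within $Q_v$ to a neighbour of $K_u$.

None of these variables was revealed before. Given the past, $K_v$ is therefore the cluster of the source $g_{K_u}$. Since $q(K_u,v)\le\sqrt\alpha$, (19) shows that $K_v$ is good with conditional probability at least $1-5\sqrt\alpha$.

Thus, given that $K_0$ is good, the exploration dominates that of the cluster of an open origin in site percolation on $\mathbb Z^2$ with parameter $1-5\sqrt\alpha$. It continues forever with a probability at least $\vartheta(\alpha)$, where $\vartheta(\alpha)\to1$ as $\alpha\to0$ by the Peierls argument.

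The good sets are disjoint, nonempty and connected to $0$. Hence
$$\theta(f')\ge(\theta-5\sqrt\alpha)\,\vartheta(\alpha)$$
for all $f'$ sufficiently close to $f$. Letting $\alpha\to0$ proves lower semicontinuity, and with it Theorem 1. ∎

## 7. Proof of Corollary 2

On the lattice, the pair $(t,J)$ corresponds to the kernel $1-e^{-tJ}$. In the continuum, rescaling space shows that it corresponds to the kernel $J(t^{-1/d}\,\cdot\,)$ at intensity one. Both correspondences are continuous into $L^1$.

Theorem 1 therefore gives joint continuity. Since $\theta(t,J)=0$ for $t<t_c(J)$, part 1 follows. Part 2 follows because $J\mathbf 1_{|x|\le N}\to J$ in $L^1$. Joint continuity also gives $\limsup_j t_c(J_j)\le t_c(J)$.

The reverse inequality is a standard consequence of subcritical sharpness, which states that the mean cluster size $\chi$ is finite for $t<t_c(J)$ ([AB] on the lattice, [CL2] in the continuum). Fix such a $t$, and let $f$ be the corresponding kernel. Given another kernel $f'$, realise the graph with kernel $\max(f,f')$ as the $f$-graph together with extra edges.

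Explore the cluster of $0$ in rounds, starting with $0$ pending. In each round, take a pending vertex and reveal its $f$-cluster among the undiscovered vertices. Then reveal the extra edges from this cluster to undiscovered vertices, and declare their endpoints pending.

Each such $f$-cluster has conditional mean size at most $\chi$. A pair known not to be an $f$-edge is an extra edge with probability $(f'-f)_+/(1-f)$. On the lattice, the denominator is at least $\kappa(f)$. In the continuum, it cancels against the same factor in the intensity of the undiscovered vertices. So each round creates at most $\chi\|f'-f\|_1/\kappa(f)$ pending vertices in conditional mean.

If $f'$ is close to $f$, this mean is less than one and the exploration terminates almost surely. Hence $t_c(J_j)\ge t$ for large $j$, which proves part 3. ∎
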